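\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\PP{\mathbf P}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\TV}{TV}

\title[Hydrodynamic limit of the massive piston]{The hydrodynamic limit of the massive piston for arbitrary times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a heavy piston driven by elastic collisions with about $N$ particles of an ideal gas in a bounded container. We show that the law of this deterministic system is quantitatively dominated by explicit Poisson measures which follow the hydrodynamic equations of Lebowitz, Piasecki and Sinai. It follows that the piston and the gas converge to the hydrodynamic solution on every time interval on which this solution is regular. This removes the restriction to two collisions per particle in the theorem of Chernov, Lebowitz and Sinai. For two Maxwellian gases with equal pressures and arbitrary temperatures, we prove that the piston stays at rest and conducts no macroscopic amount of heat up to times of order $\sqrt{\log N}$.
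\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

\subsection{General introduction}
Fix $0<a\le \frac12$, let $N$ be a large parameter and let
\[
N^a\le M\le N^{1-a}.
\]
We study a piston of mass $M$, position $X\in[0,1]$ and velocity $V$, surrounded by about $N$ particles $(x_i,v_i)\in[0,1]\times\R$ of mass one. The particles do not interact with each other. All bodies move freely between collisions and are reflected at the walls $x=0$ and $x=1$. When $x_i=X$, the velocities jump to
\begin{equation}\label{coll}
v_i'=2U-v_i,\qquad V'=2U-V,\qquad U=\frac{MV+v_i}{M+1}.
\end{equation}
A piston of mass proportional to $L^2$ in a cube of side $L$, filled with a gas of density of order one, reduces to this model with $M\sim N^{2/3}$ once space and time are divided by $L$. This is the simplest mechanical form of the piston problem, which is on Lieb's list \cite{Lieb}.

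Lebowitz, Piasecki and Sinai \cite{LPS} proposed that for $N\to\infty$ the density $f$ of the gas and the position $Y$ of the piston obey
\begin{equation*}\tag{$HE$}\label{HE}
\left\{
\begin{aligned}
&\partial_tf+v\partial_xf=0\quad\text{for }x\ne Y(t),\qquad \dot Y=W,\\
&f(t,x,v)=f(t,x,-v)\quad\text{for }x\in\{0,1\},\\
&f(t,Y(t)\pm,v)=f(t,Y(t)\pm,2W(t)-v),\\
&P_-(t)=P_+(t),\qquad P_\pm(t):=\int_\R (v-W(t))^2f(t,Y(t)\pm,v)\,dv .
\end{aligned}\right.
\end{equation*}
The difficulty in justifying \eqref{HE} comes from recollisions. A particle which returns from a wall remembers the fluctuations of the piston, and through them it is correlated with the other particles. Chernov, Lebowitz and Sinai \cite{CLS1,CLS2} proved the limit for $M\sim N^{2/3}$ and for densities close to equilibrium, with speeds bounded away from $0$ and $\infty$, \emph{on a time interval in which each particle hits the piston at most twice}. They left open the extension to later times, and as far as we know it has remained open. Other rigorous results concern a fixed number of particles (Neishtadt--Sinai \cite{NS}, Wright \cite{Wright}) or an infinite gas in equilibrium (Holley \cite{Holley}, D\"urr--Goldstein--Lebowitz \cite{DGL}). We refer to \cite{CL,CCL} for simulations and for the stability of stationary solutions of \eqref{HE}.

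Our aim is to prove the limit with no restriction on the number of collisions. We use an idea of Burq and Thomann \cite{BT}, introduced for the nonlinear Schr\"odinger equation on the line. Having no invariant measure, they compare the transported law with an explicit \emph{time dependent} family of measures by means of Liouville's theorem. The comparison has a large loss, but the loss is quantified, and it is beaten by the large deviation bounds of the local theory. The local theory can then be restarted as in Bourgain's invariant measure argument \cite{Bourgain}. Here the explicit measures are Poisson measures with intensity close to $Nf(t)$, and the loss is $e^{o(N)}$. Each restart thus returns us to independent particles, and correlations never have to be estimated. The relative entropy method of Yau \cite{Yau} is a relative of this scheme. For Hamiltonian systems it was implemented with the help of a small noise \cite{OVY}, whereas here the dynamics is not modified.

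Because of the loss, the local theory must tolerate $o(N)$ particles placed in an arbitrary way. Their energy may be much larger than $M$, so that they can shake the piston violently. The main new ingredient is a deterministic inequality (Lemma~\ref{lem-first}) which bounds from below the energy received by a particle in terms of its first collision only.

\subsection{Convergence for arbitrary times}
Let $(f,Y)$ be a solution of \eqref{HE} on $[0,T]$ which is \emph{regular} in the sense of Definition~\ref{def-reg}. Roughly speaking, $f_t=f(t,\cdot)$ is piecewise Lipschitz with compact support, and no particle arrives at the piston with zero relative velocity. No closeness to equilibrium is required.

At time $0$ the gas is a Poisson process with intensity $Nf_0$. The pair $(X,V)$ is independent of the gas, and we assume that
\begin{equation}\label{init}
|X-Y(0)|\le N^{-1/2},\qquad |V|\le1,\qquad (X,V)\text{ has a density bounded by }e^{\sqrt N}.
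\end{equation}
We call $\PP$ this law. We denote by $\mathsf m(t)=N^{-1}\sum_i\delta_{(x_i(t),v_i(t))}$ the empirical measure, and by $\|\cdot\|_*$ the bounded Lipschitz norm on measures.

\begin{thm}\label{thm1}
Let $T>0$ and let $(f,Y)$ be a regular solution of \eqref{HE} on $[0,T]$. There exists $\alpha>0$ such that for $N$ large, with probability at least $1-e^{-\sqrt N}$,
\[
\sup_{0\le t\le T}\Big(|X(t)-Y(t)|+\|\mathsf m(t)-f_t\|_*\Big)+\int_0^T\min\big(|V-W|,1\big)\,dt\le N^{-\alpha}.
\]
\end{thm}

Non stationary regular solutions exist on arbitrarily long intervals, see Appendix~\ref{app}.

\begin{rem}
The statement is weaker than that of \cite{CLS1,CLS2} in two respects. The initial state of the piston is spread over a set which may be exponentially small, but which is not a single point. The velocity of the piston converges in measure, and we do not prove that it converges uniformly. As in these works, the absence of grazing particles is an assumption, and we say nothing about the motion after it fails.
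\end{rem}

\subsection{The adiabatic piston}
Our second result needs no velocity cut-off. Fix two temperatures $\Theta_\pm>0$. Put $n_-$ particles on the left of the piston and $n_+=N-n_-$ on the right, where $n_-/N$ has a limit in $(0,1)$. Define the position $\bar Y$ of mechanical equilibrium and the pressure $p$ by
\begin{equation}\label{press}
\frac{n_-\Theta_-}{\bar Y}=\frac{n_+\Theta_+}{1-\bar Y}=Np .
\end{equation}
Let $\nu$ be the following law. The pair $(X,V)\in(0,1)\times\R$ has a density proportional to $e^{-N(X-\bar Y)^2-MV^2/2}$. Given this pair, the particles are independent, uniformly distributed in their compartments, with centred Gaussian velocities of variance $\Theta_\pm$. Let $E_\pm$ be the kinetic energies of the two gases, and set
\[
\mathcal R=|X-\bar Y|+\frac1N\Big|E_--\frac{n_-\Theta_-}2\Big|+\frac1N\Big|E_+-\frac{n_+\Theta_+}2\Big| .
\]

\begin{thm}\label{thm2}
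There exists $c>0$ such that for $N$ large, with $\nu$-probability at least $1-e^{-N/\sqrt M}$,
\[
\mathcal R(t)\le M^{-1/5}\qquad\text{for all }\ 0\le t\le c\sqrt{\log N}.
\]
\end{thm}

The two temperatures therefore persist while a typical particle hits the piston an unbounded number of times. They are expected to persist for much longer, up to times of order $M$, and we do not reach this scale.

\subsection{Plan of the paper}
Section~\ref{sec2} introduces the measures and states the quasi-invariance results. Section~\ref{sec3} contains the deterministic collision estimates, and Section~\ref{sec4} the large deviation bounds. They are combined in Section~\ref{sec5} into a local theory, which is iterated in Section~\ref{sec6} to give Theorem~\ref{thm1}. The Maxwellian case is treated in Section~\ref{sec7}. Regular solutions are constructed in the Appendix.

\subsection{Notations}
The letters $c,C$ stand for positive constants, not always the same, which do not depend on $N$, on $M$, or on the small parameters $h,\eps,\delta,\eta$. We always assume that $N$ is large enough. Velocities are right-continuous functions of time. We prove estimates at times which are not collision times, and they extend to all times by right-continuity. We write $\TV$ for the total variation, and
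\[
h_N=M^{-1/2}\log N .
\]

\section{The measures, precise statements}\label{sec2}

\subsection{The Liouville measure}
A state is a triple $z=(X,V,\omega)$, where $\omega$ is a finite subset of $[0,1]\times\R$. On states we put the measure
\[
d\mathfrak L=dX\,dV\otimes\sum_{n\ge0}\frac{N^n}{n!}\prod_{i=1}^ndx_i\,dv_i .
\]
If the numbers of particles on both sides are fixed and $X$ is replaced by $\sqrt MX$, the dynamics is the billiard in a convex polytope. We use the following classical facts \cite[Chapter 6]{CFS}: for $\mathfrak L$-almost every $z$, the trajectory $z_t=\Phi_tz$ is defined for all times, with finitely many collisions in bounded intervals, occurring one at a time; and $\Phi_t$ preserves $\mathfrak L$.

With respect to the second factor of $\mathfrak L$, the Poisson process with intensity $Ng$ has the density
\begin{equation}\label{dens}
e^{-N\int g}\prod_{(x,v)\in\omega}g(x,v).
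\end{equation}

\subsection{Regular solutions}
The first three lines of \eqref{HE} mean that $f$ is constant along the \emph{characteristics}, that is, the trajectories of one particle reflected by the walls and by the moving wall $Y$. The incoming region at time $t$ is
\[
\mathrm{In}_t=\big\{(x,v):\ |x-Y(t)|<1/A,\ \ (x-Y(t))(v-W(t))<0\big\}.
\]

\begin{defn}\label{def-reg}
A solution of \eqref{HE} on $[0,T]$ is \emph{regular} if there exists $A\ge4$ such that $W$ is $A$-Lipschitz and, for all $t\in[0,T]$:
\begin{enumerate}[(R1)]
\item $2/A\le Y(t)\le1-2/A$, $\ |W(t)|\le A$ and $P_\pm(t)\ge1/A$;
\item $0\le f_t\le A$, $\ f_t=0$ for $|v|\ge A$, and $f_t$, extended by zero to $\R^2$, has total variation at most $A$;
\item $f_t(x,v)=0$ if $|x-Y(t)|\le 1/A$ and $|v-W(t)|\le1/A$;
\item for every $0\le s\le1/A$ and every interval $J$,
\[
|\partial_xf_t|\big(\{(x,v)\in \mathrm{In}_t:\ x+sv\in J\}\big)\le A|J| .
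\]
\end{enumerate}
\end{defn}

These conditions are modelled on the piecewise smooth solutions with velocity cut-offs of \cite{CLS1}. Condition (R4) holds, for $A$ large, if the incoming part of $f_t$ is uniformly Lipschitz outside a bounded number of uniformly Lipschitz graphs $v=\gamma(x)$.

By (R3), the characteristics which carry $f$ meet $Y$ transversally. Reflection preserves the flux $|v-W|\,dv\,dt$, so the characteristic flow preserves area. Hence
\begin{equation}\label{entropy}
S:=\int(f_t\log f_t-f_t)\,dx\,dv\quad\text{does not depend on }t .
\end{equation}

\subsection{Evolution of the Poisson measures}
Let $\rho_\eps$ be a standard mollifier on $\R^2$, and define on $[0,1]\times\R$
\[
g_t^\eps=\max(f_t,\,f_t*\rho_\eps)+\eps e^{-v^2}.
\]
By (R2),
\begin{equation}\label{geps}
g^\eps_t\ge f_t,\qquad \int(g_t^\eps-f_t)\,e^{v^2/2}\,dx\,dv\le C\eps .
\end{equation}
Let $\gamma^\eps_t$ be the law under which $X$ is uniform on $(0,1)$, $V$ is a standard Gaussian variable and $\omega$ is a Poisson process with intensity $Ng^\eps_t$, the three being independent. We measure the distance from a state $z$, with empirical measure $\mathsf m$, to the solution by
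\[
\D_t(z)=|X-Y(t)|+\|\mathsf m-f_t\|_*+\frac{MV^2}N+\frac1N\sum_{i}v_i^2\,\mathbf 1_{|v_i|>4A}.
\]

\begin{thm}\label{thm3}
Under the assumptions of Theorem~\ref{thm1}, there exist $\alpha,\Gamma,\eta_0,C>0$, depending only on $a,A,T$, such that the following holds for $N^{-\alpha}\le\eta\le\eta_0$.
\begin{itemize}
\item For all $t\in[0,T]$ and all measurable sets $E$,
\begin{equation}\label{QI}
\PP(\Phi_t^{-1}E)\le e^{CN\eta|\log\eta|}\,\gamma_t^\eta(E)+e^{-N\eta^\Gamma}.
\end{equation}
\item We have
\begin{equation}\label{LD}
\PP\Big(\sup_{t\le T}\D_t(z_t)+\int_0^T\min(|V-W|,1)\,dt>2\eta\Big)\le e^{-N\eta^\Gamma}.
\end{equation}
\end{itemize}
\end{thm}

Theorem~\ref{thm1} follows by taking for $\eta$ a small negative power of $N$. For fixed $\eta$, the probability in \eqref{LD} is exponentially small in $N$.

\subsection{Evolution of the two-temperature measure}
On states with $n_\pm$ particles on the two sides, $d\nu=Z^{-1}e^{-\F}d\mathfrak L$, where
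\begin{equation}\label{defF}
\F=\frac{E_-}{\Theta_-}+\frac{E_+}{\Theta_+}+n_-\log X+n_+\log(1-X)+\frac M2V^2+N(X-\bar Y)^2 .
\end{equation}
This measure is not invariant. It satisfies an inequality of H\"older type, analogous to the one in \cite{BT}.

\begin{thm}\label{thm4}
There exist $h_0>0$ and $C>1$ such that, with $\Gamma_N(t)=C^{1+t\sqrt{\log N}}$, for all $t\ge0$, all $h_N\le h\le h_0/\Gamma_N(t)$ and all measurable sets $E$,
\[
\nu(E)\ge e^{-Nh}\quad\Longrightarrow\quad \nu(\Phi_tE)\ge \big(e^{-Nh}\big)^{\Gamma_N(t)} .
\]
\end{thm}

\section{Collision estimates}\label{sec3}

In this section we consider a trajectory on $[0,t]$, $t\le1$, along which $d\le X\le1-d$, and a function $W$ with $|W|\le A$ and $|\dot W|\le A$. Constants depend on $d$ and $A$. We denote by $\Delta_i(t)$ the sum of the jumps of $\frac12(v_i-W)^2$ at the collisions of particle $i$ \emph{with the piston} during $[0,t]$.

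\subsection{Energy and impulse}

\begin{lem}\label{lem-energy}
Set $\mathcal E=\frac M2(V-W)^2$. Then
\begin{gather}
\mathcal E(t)+\sum_i\Delta_i(t)\le \mathcal E(0)+CM+\int_0^t\mathcal E\,ds,\label{en1}\\
\Delta_i(t)\ge\frac14v_i(t)^2-C\big(1+v_i(0)^2\big)-C\int_0^tv_i^2\,ds .\label{en2}
\end{gather}
Moreover, if $MV(0)^2+\sum_i(1+v_i(0)^2)\le KN$, then
\begin{equation}\label{TV}
\sup_{[0,t]}|V|+\TV_{[0,t]}(V)\le C_K\frac NM .
\end{equation}
\end{lem}

\begin{proof}
A collision \eqref{coll} conserves momentum and energy, hence also $\mathcal E+\frac12(v_i-W)^2$. Between collisions, $\dot{\mathcal E}=-M(V-W)\dot W\le\mathcal E+CM$. This gives \eqref{en1}.

Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $1$ on $[d,1-d]$ and to $0$ at the walls. The function $\frac12(v_i-\chi(x_i)W)^2$ does not jump at the walls, its other jumps add up to $\Delta_i$, and its derivative is $O(1+v_i^2)$. This gives \eqref{en2}.

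Finally, consider the sum of $\chi(x_i)v_i$ over the particles on the left. It is $O(N)$ by conservation of energy, and so is its derivative between collisions. It decreases by $M|V'-V|$ at each collision on the left face of the piston, and has no other jumps. The right face is symmetric, so $M\TV(V)\le C_KN$. The bound on $|V|$ follows from $MV^2\le KN$.
\end{proof}

\subsection{The first collision}
We state everything for particles on the left of the piston. The right side follows by the symmetry $(x,v)\mapsto(1-x,-v)$. Define
\begin{equation}\label{Psi}
\Psi(s,V,v)=2w\max\big(-w,\ \min(W(s)-V,\,2w)\big),\qquad w=(v-W(s))_+ .
\end{equation}

\begin{lem}\label{lem-first}
Assume that particle $i$ is on the left of the piston, has initial velocity $v$, and meets no wall during $[0,t]$.
\begin{enumerate}[$(i)$]
\item If its first collision takes place at time $\theta\le t$, and if $v-W(\theta)\ge\osc_{[0,t]}W$, then
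\[
\Delta_i(t)\ge\Psi(\theta,V(\theta),v)+\tfrac12\big(v_i(t)-(2W(\theta)-v)\big)^2 .
\]
\item If $v\le\inf_{[0,t]}W$, then $\Delta_i(t)\ge\frac12(v_i(t)-v)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Each collision increases $v-v_i$. If at time $s$ this quantity jumps from $j$ to $j'$, the contribution to $\Delta_i$ is
\[
\int_j^{j'}\big(r-(v-W(s))\big)\,dr .
\]
This proves $(ii)$. For $(i)$, set $w=v-W(\theta)$ and $j_\infty=v-v_i(t)$, and let $j_1$ be the size of the first jump. At the later collisions $v-W(s)\le2w$, so
\[
\Delta_i(t)\ge\tfrac12j_\infty^2-wj_1-2w(j_\infty-j_1)=\tfrac12(j_\infty-2w)^2+w(j_1-2w).
\]
By \eqref{coll}, $j_1-2w=2(W(\theta)-U)$. The velocity $U$ is at most $v$, and at most the outgoing velocity $V(\theta)$ of the piston. Hence
\[
w(j_1-2w)\ge2w\max\big(-w,\,W(\theta)-V(\theta)\big)\ge\Psi(\theta,V(\theta),v).\qedhere
\]
\end{proof}

\subsection{Integration over the initial position}
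Let $X:[0,t]\to[0,1]$ be any continuous piecewise affine path, with right derivative $V$. For $x<X(0)$, let $\theta$ be the first time at which $x+v\theta=X(\theta)$, and set
\begin{equation}\label{psi}
\psi_X(x,v)=\Psi(\theta,V(\theta),v).
\end{equation}
We set $\psi_X(x,v)=0$ if there is no such $\theta<t$, or if $x\ge X(0)$. Let
\[
G_v(s)=\max_{r\le s}\big(vr-X(r)\big).
\]
For almost every $s$, either $\dot G_v=0$ or $\dot G_v=v-V>0$. In the second case, the line of velocity $v$ which is first hit at time $s$ starts from $x=-G_v(s)$. Hence, for bounded $\varphi$ and $k=1,2$,
\begin{equation}\label{cov}
\int\varphi(x)\,\psi_X(x,v)^k\,dx=\int_0^t\varphi(-G_v(s))\,\Psi(s,V(s),v)^k\,\dot G_v(s)\,ds .
\end{equation}

Let $w>0$ and $u=V-W\le w$, so that $\Psi=2w\min(-u,2w)$. Put $Q_w(u)=\min(u^2,w|u|)$. Distinguishing $u\ge-2w$ from $u<-2w$, we find
\begin{equation}\label{elem}
\Psi\cdot(w-u)\ge-2w^2u+2wQ_w(u),\qquad \Psi^2\cdot(w-u)\le24\,w^3Q_w(u).
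\end{equation}

\section{Large deviation bounds}\label{sec4}

The path of the piston depends on all the particles, so we need a bound for the sum of the $\psi_X$ which is uniform in $X$. We use the bracketing argument from the theory of empirical processes. It applies because, by \eqref{TV}, a path is described with sufficient accuracy by $o(N)$ bits.

\begin{prop}\label{prop-unif}
Let $K\ge1$. Let $\Psi(s,V,v)$ be a measurable function which vanishes for $|v|>N$, such that $|\Psi|$ and the Lipschitz constant of $\Psi$ in $(s,V)$ are at most $K(1+v^2)$. Define $\psi_X$ by \eqref{psi}. Let $0\le g\le Ke^{-v^2/K}$ on $[0,1]\times\R$. Let $\omega$ be a Poisson process with intensity $Ng$, or a sample of $N\int g$ independent points with density proportional to $g$.

There exist $\lambda_0,C>0$, depending only on $K$, with the following property. If $0<\lambda\le\lambda_0$ and $h\ge h_N$, then with probability at least $1-e^{-Nh}$,
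\[
\frac1N\sum_{(x,v)\in\omega}\psi_X(x,v)\ge\int\big(\psi_X-\lambda\psi_X^2e^{\lambda|\psi_X|}\big)g\,dx\,dv-\frac{Ch}\lambda
\]
for all $t\le1$ and all paths $X$ on $[0,t]$ such that $\sup|V|+\TV(V)\le KN/M$.
\end{prop}

\begin{proof}
Set $\eps=M^{-1/2}$ and $\sigma=\sqrt M/N\le\eps$. For each path we choose a partition $0=t_0<\dots<t_m=t$ such that
\[
t_{k+1}-t_k\le\sigma,\qquad |V-V(t_k)|\le\eps\ \text{ on }[t_k,t_{k+1}),\qquad m\le\frac1\sigma+\frac{\TV(V)}\eps+1\le\frac C\sigma .
\]
The \emph{type} of the path is the list of the numbers $t_k,X(t_k),V(t_k)$, rounded to multiples of $N^{-2}$. There are at most $N^{C/\sigma}=e^{CNh_N}$ types.

A path is within $2\eps\sigma=2/N$ of its affine interpolation at the times $t_k$. For $|v|\le N$, the type therefore determines each $G_v(t_k)$ up to $C/N$. The line $(x,v)$ is first hit in $(t_k,t_{k+1})$ when $G_v(t_k)<-x<G_v(t_{k+1})$, and $\psi_X(x,v)=0$ when $-x\notin[G_v(0),G_v(t)]$.

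Fix a path $X^0$ of a given type. For each $v$, discard the $x$ such that $-x$ is within $C/N$ of one of the values $G_v(t_k)$ of this path. They have measure at most $Cm/N\le C\eps$. For the remaining $x$, all the paths of the type satisfy $|\psi_X-\psi_{X^0}|\le C\eps(1+v^2)$. Define $\widehat\psi=-K(1+v^2)$ on the discarded set and $\widehat\psi=\psi_{X^0}-C\eps(1+v^2)$ elsewhere. For all paths of the type,
\begin{equation}\label{bracket}
\widehat\psi\le\psi_X,\qquad|\widehat\psi|\le C(1+v^2),\qquad\int_0^1(\psi_X-\widehat\psi)\,dx\le C\eps(1+v^2).
\end{equation}

For both kinds of $\omega$, the expectation of $\exp(-\lambda\sum_\omega\widehat\psi)$ is at most $\exp(-N\int(1-e^{-\lambda\widehat\psi})g)$. By Markov's inequality and a union bound over the types, with probability at least $1-e^{-Nh}$ we have for all types
\[
\frac\lambda N\sum_\omega\widehat\psi\ge\int(1-e^{-\lambda\widehat\psi})\,g-Ch .
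\]
If $\lambda_0$ is small, \eqref{bracket} allows us to replace $\widehat\psi$ by $\psi_X$ on both sides, at the cost of $C\eps\le Ch$. We conclude with $1-e^{-y}\ge y-y^2e^{|y|}$.
\end{proof}

\begin{lem}\label{lem-equi}
Let $0\le f\le A$ be supported in $\Lambda=[0,1]\times[-A,A]$, let $\omega$ be a Poisson process with intensity $Nf$, and let $N^{-1/2}\le h\le1$. With probability at least $1-e^{-Nh}$,
\[
\Big|\frac1N\sum_\omega\varphi-\int\varphi f\Big|\le C\sqrt h
\]
for every $\varphi$ with $|\varphi|\le1$ which is $1$-Lipschitz on each cell of some partition of $\Lambda$ by at most ten straight lines.
\end{lem}

\begin{proof}
Cover $\Lambda$ by a grid of at most $C/h\le CNh$ squares $\square$ of side $\sqrt h$. For a given choice of signs, the exponential Markov inequality with parameter $\sqrt h$ shows that $\sum_\square\pm(\#(\omega\cap\square)-N\int_\square f)$ exceeds $C'N\sqrt h$ with probability at most $e^{(C-C')Nh}$. A union bound over the signs gives
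\[
\sum_\square\Big|\frac{\#(\omega\cap\square)}N-\int_\square f\Big|\le C'\sqrt h
\]
with the required probability, for $C'$ large. The squares which meet one of the lines have total area $O(\sqrt h)$, and $\varphi$ oscillates by $O(\sqrt h)$ on each of the others.
\end{proof}

\section{The local theory}\label{sec5}

Let $(f,Y)$ be a regular solution on $[0,T]$.

\begin{prop}\label{prop-local}
There exist $\tau,h_0,C>0$, depending only on $A$, such that the following holds for $0\le t_0<T$ and $N^{-a/3}\le h\le h_0$. Let $\omega^0$ be a Poisson process with intensity $Nf_{t_0}$. With probability at least $1-4e^{-Nh}$, for \emph{every} $(X,V,\omega^1)$ such that
\begin{equation}\label{hyp}
|X-Y(t_0)|\le h,\qquad MV^2\le Nh,\qquad\sum_{\omega^1}(1+v^2)\le Nh,
\end{equation}
and such that the trajectory of $z=(X,V,\omega^0\cup\omega^1)$ is defined, we have, with $\tau'=\min(\tau,T-t_0)$,
\begin{equation}\label{concl}
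\sup_{s\le\tau'}\D_{t_0+s}(\Phi_sz)+\int_0^{\tau'}\min\big(|V(s)-W(t_0+s)|,1\big)\,ds\le C\sqrt h .
\end{equation}
\end{prop}

\begin{proof}
We may assume that $t_0=0$. Set $\kappa=1/(4A)$ and take $\tau\le1/(8A^2)$.

\medskip
\underline{Step 1: envelopes of the path.} Let $\xi=X-Y$ and $u=V-W$. Since $u$ may be very large, we work with the envelopes
\[
\xi_-(s)=\min_{r\le s}\big(\xi(r)+\kappa(s-r)\big),\qquad \xi_+(s)=\max_{r\le s}\big(\xi(r)-\kappa(s-r)\big),
\]
as in the rising sun lemma. They are Lipschitz functions, $\xi_-\le\xi\le\xi_+$ and $\xi_\pm(0)=\xi(0)$. Let $u_\pm=\dot\xi_\pm$ and $B_\pm=\{s\le t:\xi_\pm(s)\ne\xi(s)\}$. We have $u_\pm=\mp\kappa$ on $B_\pm$ and $u_\pm=u$ almost everywhere outside $B_\pm$. Moreover $u_-\le\kappa$ and $u_+\ge-\kappa$. Define
\[
q_\pm(t)=\int_0^t\min(u_\pm^2,|u_\pm|)\,ds,\qquad q=q_-+q_+,\qquad \ell(t)=\int_0^t(|u_-|+|u_+|)\,ds .
\]
Then
\begin{equation}\label{ell}
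\ell\le q+\sqrt{2\tau q},\qquad \sup_{[0,t]}\max(|\xi|,|\xi_\pm|)\le h+\ell,\qquad|B_\pm|\le C\min(\ell,q_\pm).
\end{equation}
The function $q$ is continuous and nondecreasing, and $q(0)=0$. Until the end of Step 4 we consider times $t\le\tau'$ such that $q(t)\le q_0$, where $q_0$ is a small constant. If $q_0$ and $h_0$ are small, then $h+\ell\le\kappa$, and Section~\ref{sec3} applies with $d=1/A$.

\medskip
\underline{Step 2: the mean value.} Let $\psi^-$ be given by \eqref{Psi} and \eqref{psi} for the path of the piston on $[0,t]$, restricted to $|v|\le A$. Let $\psi^+$ be its analogue on the right. Let $g^\pm$ be the restrictions of $f_0$ to $\mathrm{In}_0\cap\{\pm(x-Y(0))>0\}$. We claim that for $\tau,q_0,h_0$ small,
\begin{equation}\label{mean}
\sum_\pm\int\psi^\pm g^\pm\ge cq-Ch,\qquad\sum_\pm\int(\psi^\pm)^2g^\pm\le Cq .
\end{equation}

To remove the jump of $g^-$ at $x=Y(0)$, we set
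\begin{equation}\label{fminus}
f^-(x,v)=f_0\big(\min(x,Y(0))-,\,v\big)\,\mathbf 1_{v>W(0)} .
\end{equation}
The lines considered below start within $1/(2A)$ of $Y(0)$. For them, (R3) shows that only velocities with $3\kappa\le w(s):=v-W(s)\le2A$ on $[0,\tau']$ contribute, and we restrict to those. Replacing $g^-$ by $f^-$ only affects the lines with $Y(0)\le x<X(0)$, so it changes $\int\psi^-g^-$ by $O(h)$.

Let $\widetilde G_v(s)=vs-Y(s)-\xi_-(s)$. This function has derivative $w-u_->0$ and lies above $vs-X(s)$. Hence $D_v:=\widetilde G_v-G_v$ satisfies
\begin{equation}\label{Dv}
0\le D_v\le\xi-\xi_- .
\end{equation}
Let us check that almost everywhere
\begin{equation}\label{point}
\Psi\,\dot G_v\ge-2w^2u_-+2wQ_w(u_-)-2w(w-2\kappa)\dot D_v .
\end{equation}
Outside $B_-$ we have $\dot D_v=0$, $u_-=u$ and $\dot G_v=w-u$, so this is \eqref{elem}. On $B_-$ we have $u_-=\kappa$ and $\dot D_v=w-\kappa-\dot G_v$, so \eqref{point} reads
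\[
\Psi\,\dot G_v\ge2w\big[(w-2\kappa)\dot G_v-(w-\kappa)^2\big].
\]
This is clear if $\dot G_v=0$ or if $\Psi=4w^2$. Otherwise $\Psi=2w(\dot G_v-w)$, and the difference of the two sides is $2w(\dot G_v-w+\kappa)^2\geq0$.

Set
\[
\widetilde f(s,v)=f^-(-\widetilde G_v(s),v),\qquad p_-(s)=2\int w^2\widetilde f(s,v)\,dv .
\]
Let $I$ be a component of $B_-$, with left endpoint $s_I$. For $s\in \overline I$, the lines of velocity $v$ starting from $-G_v(s)$ and from $-\widetilde G_v(s)$ pass at time $s_I$ through $[X(s_I)-2A|I|,X(s_I)]$. By (R4), the oscillation of $f^-(\cdot,v)$ over these starting points is $O(|I|)$ after integration in $v$. We also have
\[
\osc_Iw\le A|I|,\qquad\int_I\big(\dot G_v+|\dot D_v|\big)\,ds\le C|I| .
\]
Thus, with an error $O(|I|^2)$, we may replace $f^-(-G_v,v)$ by $\widetilde f$ in \eqref{cov}, apply \eqref{point}, and freeze the coefficient of $\dot D_v$ at the right endpoint of $I$. Now $D_v$ vanishes at both ends of $I$, unless the right end is $t$, in which case we use \eqref{Dv}. Summing over $I$, and using $wQ_w(u_-)\ge cw^2\min(u_-^2,|u_-|)$, we obtain
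\begin{equation}\label{left}
\int\psi^-f^-\ge-\int_0^tp_-u_-\,ds-p_-(t)(\xi-\xi_-)(t)+c\,q_-\inf p_--C|B_-|^2 .
\end{equation}
By symmetry,
\begin{equation}\label{right}
\int\psi^+f^+\ge\int_0^tp_+u_+\,ds-p_+(t)(\xi_+-\xi)(t)+c\,q_+\inf p_+-C|B_+|^2 .
\end{equation}

The characteristics which arrive at $Y$ during $[0,\tau']$ have not been reflected since time $0$. The common value of the two pressures in \eqref{HE} is therefore
\[
P(s)=2\int w^2f^\pm(Y(s)-vs,v)\,dv\ge1/A .
\]
By (R4), $P$ is Lipschitz and $|p_\pm-P|\le C|\xi_\pm|$. In particular $p_\pm\ge1/(2A)$. We add \eqref{left} and \eqref{right}, and replace $p_\pm$ by $P$ in the first two terms, which costs $C(h+\ell)^2$ by \eqref{ell}. These terms become
\[
\int_0^tP\,(u_+-u_-)\,ds-P(t)(\xi_+-\xi_-)(t)=-\int_{B_-\cup B_+}\dot P\,(\xi_+-\xi_-)\,ds\ge-C(h+\ell)^2 .
\]
Since $(h+\ell)^2\le C(h+q_0q+\tau q)$, the first bound in \eqref{mean} follows. For the second one we use \eqref{cov}, together with \eqref{elem} outside $B_-$ and $\int_{B_-}\dot G_v\le2A|B_-|\le Cq_-$.

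\medskip
\underline{Step 3: the good event.} Fix $\lambda>0$ small, depending on the constants in \eqref{mean}. We assume that $\omega^0$ satisfies the conclusion of Proposition~\ref{prop-unif} for $g^-$ and for $g^+$, and that of Lemma~\ref{lem-equi}. We also assume that it has at most $CNh$ points in the strip $|x-Y(0)|\le h$. This event has probability at least $1-4e^{-Nh}$ and does not depend on $(X,V,\omega^1)$. On it $\#\omega^0\le CN$, so \eqref{TV} holds and Proposition~\ref{prop-unif} applies to the actual path of the piston.

Let $\psi_i$ be the value of $\psi^\pm$ at the initial state of particle $i$ if this state is in $\omega^0\cap\mathrm{In}_0$, the sign being that of $x_i(0)-Y(0)$. Let $\psi_i=0$ for the other particles. By \eqref{mean},
\begin{equation}\label{sumpsi}
\sum_i\psi_i\ge N\big(cq(t)-Ch\big).
\end{equation}

\medskip
\underline{Step 4: the energy estimate.} A particle is \emph{exceptional from the start} if it belongs to $\omega^1$ or to the strip $|x-Y(0)|\le h$. Any other particle starts on the same side of $X(0)$ and of $Y(0)$. It \emph{becomes exceptional} when it reaches a wall after having hit the piston. Define
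\[
r_i(s)=\begin{cases}
1+v_i(s)^2&\text{if $i$ is exceptional at time $s$},\\
0&\text{otherwise, if $i$ has not yet hit the piston},\\
\big(v_i(s)-2W(\theta_i)+v_i(0)\big)^2&\text{otherwise, if $i$ started in $\mathrm{In}_0$},\\
\big(v_i(s)-v_i(0)\big)^2&\text{in the remaining case},
\end{cases}
\]
where $\theta_i$ is the time of the first collision with the piston. We claim that the particles which are not exceptional from the start satisfy
\begin{equation}\label{each}
\Delta_i(t)\ge\psi_i+\tfrac14r_i(t)-C\int_0^tr_i\,ds .
\end{equation}
Before its first collision such a particle travels at most $A\tau\le1/(8A)$. If it hits the piston, it has therefore started within $1/A$ of $Y(0)$ and has met no wall before. By (R3), one of the two cases of Lemma~\ref{lem-first} applies, and gives \eqref{each} as long as the particle is not exceptional. During this period $|v_i|\le3A+\sqrt{r_i}$. To become exceptional the particle has to cover a distance at least $1/A$, which forces
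\[
\int_0^t\sqrt{r_i}\,ds\ge\frac1{2A},\qquad\text{hence}\qquad\int_0^tr_i\,ds\ge\frac1{4A^2\tau}\ge1 .
\]
In this case \eqref{each} follows from \eqref{en2}, since $\psi_i$ and $v_i(0)$ are bounded.

For the particles which are exceptional from the start, \eqref{en2} gives \eqref{each} with an additional error $C(1+v_i(0)^2)$. These errors add up to at most $CNh$. We insert \eqref{each} and \eqref{sumpsi} into \eqref{en1}, and use $M\le Nh$. The quantity $\mathcal Y=\mathcal E+\sum_ir_i+Nq$ then satisfies $\mathcal Y(t)\le CNh+C\int_0^t\mathcal Y$, and therefore
\begin{equation}\label{Y}
\mathcal E(t)+\sum_ir_i(t)+Nq(t)\le CNh .
\end{equation}
If $Ch_0<q_0$, the function $q$ cannot reach $q_0$, so \eqref{Y} holds for all $t\le\tau'$.

\medskip
\underline{Step 5: proof of \eqref{concl}.} By \eqref{Y} and \eqref{ell}, $b:=\sup_{[0,\tau']}|\xi|\le C\sqrt h$, and the integral in \eqref{concl} is at most $\ell+|B_-|\le C\sqrt h$. Also $MV^2\le CNh$ and $v_i^2\mathbf 1_{|v_i|>4A}\le16r_i$. It remains to estimate the empirical measure.

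By \eqref{Y}, at most $CNh$ particles are exceptional at time $t$. For $i\in\omega^0$, let $(x_i^*,v_i^*)$ be the characteristic with the same initial state. For a particle which is not exceptional at time $t$, and for $s\le t$, we have
\[
|v_i(s)-v_i^*(s)|\le\sqrt{r_i(s)}+Cb+C\,\mathbf 1_{\{|x_i(0)+sv_i(0)-Y(s)|\le b\}} .
\]
This is immediate if the particle did not start in $\mathrm{In}_0$. If it did, its line approaches and crosses $Y$ with relative speed at least $3\kappa$. When the indicator vanishes, either the particle and the characteristic are both still unreflected, or both have been reflected, at times which differ by at most $b/(3\kappa)$.

We sum over $i$, using \eqref{Y}, the Cauchy--Schwarz inequality and Lemma~\ref{lem-equi}, and then integrate in time. This gives $\sum_i(|x_i-x_i^*|+|v_i-v^*_i|)(t)\le CN\sqrt h$, the sum being over the non exceptional particles. Finally, outside the box of (R3), the characteristic flow from $0$ to $t$ is uniformly Lipschitz on the cells cut out of $\Lambda$ by the eight lines
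\[
x+vt\in\{0,1,Y(t)\},\qquad x-Y(0)\in\{0,\pm1/A\},\qquad v-W(0)=\pm1/A .
\]
By Lemma~\ref{lem-equi}, the empirical measure of the $(x_i^*,v_i^*)(t)$ is within $C\sqrt h$ of $f_t$. Hence $\|\mathsf m(t)-f_t\|_*\le C\sqrt h$.
\end{proof}

\section{Quasi-invariance and global convergence}\label{sec6}

\subsection{Comparison of the measures}

\begin{prop}\label{prop-QI}
Let $N^{-1/2}\le\eps\le\frac12$. For all $t\in[0,T]$ and all measurable sets $E$,
\[
\PP\big(z_t\in E,\ \D_t(z_t)\le\eps^3\big)\le e^{CN\eps|\log\eps|}\,\gamma_t^\eps(E)+e^{-cN\eps^2}.
\]
\end{prop}

\begin{proof}
For $0<\lambda\le1$, the expectation of $\prod_\omega f_0^\lambda$ under $\PP$ is
\[
\exp\Big(N\int f_0(f_0^\lambda-1)\Big)\le\exp\Big(N\lambda\int f_0\log f_0+CN\lambda^2\Big).
\]
We take $\lambda=c\eps$ in Markov's inequality, and use \eqref{dens} and \eqref{init}. Outside a set of probability at most $e^{-cN\eps^2}$, we get
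\begin{equation}\label{upper}
\frac{d\PP}{d\mathfrak L}\le e^{N(S+2\eps)} .
\end{equation}

Next let $z$ satisfy $\D_t(z)\le\eps^3$. Put $g'=f_t*\rho_\eps+\eps e^{-v^2}\le g^\eps_t$. On $\{|v|\le5A\}$, the function $\log g'$ and its gradient are $O(\eps^{-2})$. For $|v|>4A$ it equals $\log\eps-v^2$. Cutting it off between these two regions, we obtain
\[
\frac1N\sum_\omega\log g^\eps_t\ge\int f_t\log g'-C\eps .
\]
Where $f_t\ge g'$, we have
\[
f_t\log\frac{f_t}{g'}\le(f_t-g')\Big(1+\log\frac{f_t}{g'}\Big)\le C|\log\eps|\,|f_t-f_t*\rho_\eps| .
\]
By (R2), it follows that $\int f_t\log g'\ge\int f_t\log f_t-C\eps|\log\eps|$. Together with \eqref{dens}, \eqref{entropy}, \eqref{geps} and $V^2\le N\eps^3$, this gives
\begin{equation}\label{lower}
\frac{d\gamma_t^\eps}{d\mathfrak L}(z)\ge e^{N(S-C\eps|\log\eps|)} .
\end{equation}

Let $E'=E\cap\{\D_t\le\eps^3\}$. By \eqref{upper} and the invariance of $\mathfrak L$,
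\[
\PP(\Phi_t^{-1}E')\le e^{N(S+2\eps)}\,\mathfrak L(E')+e^{-cN\eps^2},
\]
and we conclude with \eqref{lower}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}
Let $\delta\ge N^{-a/4}$ be smaller than a suitable constant. Set $\eps=\delta^{1/3}$ and $h=\delta^{1/6}$, so that the right-hand side of \eqref{concl} is at most $\delta^{1/13}$. For $t_0<T$, let $E(t_0,\delta)$ be the set of states $z$ such that $\D_{t_0}(z)\le\delta$ and the left-hand side of \eqref{concl} exceeds $\delta^{1/13}$.

Under $\gamma^\eps_{t_0}$, the gas is the union of two independent Poisson processes $\omega^0$ and $\omega^1$, with intensities $Nf_{t_0}$ and $N(g^\eps_{t_0}-f_{t_0})$. The first two conditions in \eqref{hyp} hold on $E(t_0,\delta)$. By \eqref{geps} and the exponential Markov inequality, the third one fails with probability at most $e^{CN\eps-Nh/2}$. Proposition~\ref{prop-local} gives
\[
\gamma^\eps_{t_0}\big(E(t_0,\delta)\big)\le4e^{-Nh}+e^{CN\eps-Nh/2}.
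\]
Since $h=\sqrt\eps$, this beats the loss in Proposition~\ref{prop-QI}, and
\begin{equation}\label{step}
\PP\big(z_{t_0}\in E(t_0,\delta)\big)\le e^{-Nh/4}+e^{-cN\eps^2}\le e^{-N\delta}.
\end{equation}

Let $k=\lceil T/\tau\rceil$ and $\delta_j=\eta^{13^{k-j}}$ for $0\le j\le k$. If $\alpha\le\frac a4\,13^{-k}$, then $\delta_0\ge N^{-a/4}$. By \eqref{init} and Lemma~\ref{lem-equi}, $\D_0(z_0)\le\delta_0$ outside an event of probability $e^{-cN\delta_0^2}$. Assume that this holds and that $z_{j\tau}\notin E(j\tau,\delta_j)$ for all $j<k$. By induction, $\D_{j\tau}(z_{j\tau})\le\delta_j$ for $j<k$, and the quantity in \eqref{LD} is at most $\delta_1+\dots+\delta_k\le2\eta$. By \eqref{step}, the excluded events have total probability at most
\[
e^{-cN\delta_0^2}+ke^{-N\delta_0}\le e^{-N\delta_0^3}.
\]
This proves \eqref{LD}. To get \eqref{QI}, apply \eqref{LD} with $\eta^3/2$ in place of $\eta$, and Proposition~\ref{prop-QI} with $\eps=\eta$. Then increase $\Gamma$ and decrease $\alpha$. \qed

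\section{The Maxwellian case}\label{sec7}

Now the gas contains grazing particles and arbitrarily fast ones. The first are harmless, because we take $W=0$, so that Lemma~\ref{lem-first} applies to all velocities. The second force us to use short time steps. Choose $d>0$ with $8d\le\bar Y\le1-8d$, and set
\[
R=C_1\sqrt{\log N},\qquad\tau_N=\frac d{4R},
\]
where $C_1$ is a large constant.

\subsection{The local estimate}

\begin{prop}\label{prop-max}
There exist $h_0,C>0$ such that for $h_N\le h\le h_0$, outside a set of $\nu$-measure at most $e^{-2Nh}$, we have for all $t\le\tau_N$
\[
|\F(z_t)-\F(z_0)|\le CNh,\qquad\mathcal R(t)\le C\sqrt h .
\]
\end{prop}

\begin{proof}
\underline{Step 1: the good event.} If $C_1$ is large, then $\exp(cv^2\mathbf 1_{|v|>R})$ has mean at most $1+1/N$ under both Maxwellians. By the exponential Markov inequality, we may assume that at time $0$
\begin{equation}\label{good}
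\mathcal R\le C\sqrt h,\qquad MV^2+\sum_{|v_i|>R}v_i^2\le CNh .
\end{equation}
Conditionally on $X(0)$, we apply Proposition~\ref{prop-unif} to each of the two gases, with $3h$ in place of $h$. The function $\Psi$ is given by \eqref{Psi} with $W=0$, restricted to $|v|\le R$, and $\lambda$ is chosen in Step 2. All these events can be arranged to hold outside a set of measure $e^{-2Nh}$. We consider times $t\le\tau_N$ such that $|X-\bar Y|\le d$ on $[0,t]$. Then \eqref{TV} holds. We write $y=X(t)-X(0)$.

\medskip
\underline{Step 2: the mean value.} On the left, $g=\frac{n_-}{NX(0)}\mathcal M(v)\mathbf 1_{x<X(0)}$, where $\mathcal M$ is the Gaussian density of variance $\Theta_-$. For $0<v\le R$, set
\[
X_v(s)=vs-G_v(s)=\min_{r\le s}\big(X(r)+v(s-r)\big),\qquad q_v=\int_0^tQ_v(\dot X_v)\,ds .
\]
We have $\dot X_v=V$ where $\dot G_v>0$, and $\dot X_v=v$ elsewhere. The points $-G_v(s)$ lie in $(0,X(0)]$, and $X_v(t)\le X(t)$. So \eqref{cov}, and \eqref{elem} with $w=v$ and $u=\dot X_v$, give
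\begin{equation}\label{mv}
\int_0^{X(0)}\psi_X\,dx\ge-2v^2y+2vq_v,\qquad\int_0^{X(0)}\psi_X^2\,dx\le24v^3q_v .
\end{equation}

We claim that $q_v\le Cv^2q_{v'}$ for $\frac12\le v'\le1\le v$. Indeed, $X_{v'}\le X_v\le X$. Outside $B=\{X_{v'}<X\}$, the derivatives of $X_v$ and $X_{v'}$ agree almost everywhere, and $Q_v\le2vQ_{v'}$. On a component $I$ of $B$ we have $\dot X_v\le v$ and $\int_I\dot X_v\ge v'|I|\ge0$, so $\int_IQ_v(\dot X_v)\le2v^2|I|$. Since $(v')^2|B|\le q_{v'}$, the claim follows.

Set $q_-=\int_0^1vq_v\,dv$. By the claim and $|\psi_X|\le4v^2$, we have $\int\psi_X^2e^{\lambda|\psi_X|}g\le Cq_-$ for all small $\lambda$. We fix $\lambda$ small enough, and obtain from \eqref{mv} and Proposition~\ref{prop-unif}
\[
\frac1N\sum_{\rm left}\psi_i\ge-p_-y+cq_--Ch,\qquad p_-=\frac{n_-}{NX(0)}\int_0^R2v^2\mathcal M\,dv=p+O(\sqrt h).
\]
Here $\psi_i$ is the value of $\psi_X$ at the initial state of particle $i$. The symmetric estimate holds on the right, with a quantity $q_+$. Let $q=q_-+q_+$. For $v\in[\frac12,1]$, we have $-y\le\int_0^t|\dot X_v|\le2q_v+\sqrt{q_v}$. Together with the symmetric bound and $|y|\le1$, this gives
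\begin{equation}\label{y}
y^2\le Cq .
\end{equation}

\medskip
\underline{Step 3: the heat exchanged.} With $W=0$, $\Delta_i(t)$ is the change in the kinetic energy of particle $i$. If $|v_i(0)|>R$, we only use $\Delta_i\ge-\frac12v_i(0)^2$. Any other particle which reaches the piston has met no wall before. For these other particles, we set $r_i=0$ before the first collision with the piston. After it, we let $r_i$ be the square which appears in Lemma~\ref{lem-first}, until the particle meets a wall, and $r_i=v_i^2$ from then on. We have
\[
\Delta_i(t)\ge\psi_i+\tfrac12r_i(t)-\frac5{\tau_N}\int_0^tr_i\,ds .
\]
Before the wall is reached, this follows from Lemma~\ref{lem-first}, and $|v_i|\le R+\sqrt{r_i}$. Reaching the wall thus requires $\int\sqrt{r_i}\ge6d$, hence $\int r_i\ge\tau_NR^2$. The inequality then follows from $\psi_i+\frac12v_i(0)^2\le5R^2$.

Let $r_\pm$ be the sums of the $r_i$ on the two sides. The amounts of heat received by the two gases,
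\[
\mathcal Q_-=E_-(t)-E_-(0)+Npy,\qquad\mathcal Q_+=E_+(t)-E_+(0)-Npy,
\]
satisfy, by Step 2 and \eqref{good},
\begin{equation}\label{heat}
\mathcal Q_\pm\ge cNq_\pm-CN\sqrt{hq}-CNh+\tfrac12r_\pm(t)-\frac5{\tau_N}\int_0^tr_\pm\,ds .
\end{equation}
By conservation of energy, $\mathcal Q_-+\mathcal Q_+=\frac M2(V(0)^2-V(t)^2)$. We add the two inequalities \eqref{heat} and apply Gronwall's lemma on an interval of length at most $\tau_N$. This gives
\[
MV(t)^2+Nq+r_-+r_+\le CNh .
\]
By \eqref{y}, $|y|\le C\sqrt h$. For $h_0$ small, the condition $|X-\bar Y|\le d$ therefore holds on all of $[0,\tau_N]$. Going back to \eqref{heat}, we find $\mathcal Q_\pm\ge-CNh$. Since their sum is at most $CNh$, we have $|\mathcal Q_\pm|\le CNh$. This implies the bound on $\mathcal R(t)$.

Finally, by \eqref{press}, the variation of $E_-/\Theta_-+n_-\log X$ is
\[
\frac{\mathcal Q_-}{\Theta_-}+n_-\Big(\log\frac{X(t)}{X(0)}-\frac y{\bar Y}\Big)=O(Nh).
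\]
The same holds on the right, and the last two terms of \eqref{defF} are $O(Nh)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm4}}
Let $t\le\tau_N$, $h_N\le h\le h_0$ and $\nu(E)\ge e^{-Nh}$. The conclusion of Proposition~\ref{prop-max} holds on a subset of $E$ of measure at least $\frac12e^{-Nh}$. Since $\Phi_t$ preserves $\mathfrak L$,
\[
\nu(\Phi_tE)=\int_Ee^{\F(z)-\F(\Phi_tz)}\,d\nu(z)\ge e^{-C_2Nh}
\]
for some $C_2>1$. For general $t$, we apply this $\lceil t/\tau_N\rceil$ times, with $h,C_2h,C_2^2h,\dots$ \qed

\subsection{Proof of Theorem~\ref{thm2}}
Since $M\ge N^a$, we can choose $c>0$ such that $\Gamma_N(t)\le M^{1/20}$ for $t\le c\sqrt{\log N}$. Let $\mathcal B$ be the exceptional set of Proposition~\ref{prop-max} for $h=M^{1/20}h_N$. Then $\nu(\mathcal B)<e^{-\Gamma_N(t)Nh_N}$, so Theorem~\ref{thm4} implies
\[
\nu(\Phi_t^{-1}\mathcal B)<e^{-Nh_N},\qquad 0\le t\le c\sqrt{\log N}.
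\]
We use this at the $O(\log N)$ multiples of $\tau_N$ in this interval. Outside a set of measure $Ce^{-Nh_N}\log N\le e^{-N/\sqrt M}$, we obtain on the whole interval
\[
\mathcal R(t)\le CM^{-9/40}\sqrt{\log N}\le M^{-1/5}.
\]
This completes the proof. \qed

\appendix
\section{Construction of regular solutions}\label{app}

Let $\pi_\pm\ge0$ be even functions of bounded variation, supported in $\{v_0\le|v|\le v_1\}$ with $v_0>0$, and such that $\int v^2\pi_-=\int v^2\pi_+>0$. For $Y_*\in(0,1)$, the density equal to $\pi_-(v)$ for $x<Y_*$ and to $\pi_+(v)$ for $x>Y_*$ is a stationary regular solution.

To obtain other solutions, call $(f_0,Y_0,W_0)$ \emph{admissible} if $Y_0\in(0,1)$, if $f_0\ge0$ has compact support, is Lipschitz on each side of $x=Y_0$ and vanishes near $(Y_0,W_0)$, and if the last three lines of \eqref{HE} hold at $t=0$ with positive pressure.

\begin{prop}\label{prop-exist}
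\begin{enumerate}[$(i)$]
\item Every admissible triple is the initial value of a regular solution on some interval $[0,\tau]$, and this solution is admissible at each time.
\item Assume that $\pi_\pm$ are Lipschitz. For every $T>0$ there exists $\eps>0$ such that the solution extends to a regular solution on $[0,T]$ as soon as
\begin{equation}\label{close}
\begin{gathered}
|Y_0-Y_*|+|W_0|\le\eps,\qquad|f_0-\pi_\pm|\le\eps\ \text{ for }\pm(x-Y_0)>0,\\
\operatorname{supp}f_0\subset\{v_0-\eps\le|v|\le v_1+\eps\}.
\end{gathered}
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
$(i)$ Define $f^-$ by \eqref{fminus}, and $f^+$ symmetrically. The function
\[
F(t,x,W)=\int(v-W)^2(f^--f^+)(x-vt,v)\,dv
\]
vanishes at $(0,Y_0,W_0)$. Near this point it is Lipschitz, and
\[
\partial_WF=-2\int|v-W|\,(f^-+f^+)(x-vt,v)\,dv\le-c .
\]
Hence it has a unique nearby zero $W=\mathcal W(t,x)$, which is Lipschitz. We solve $\dot Y=\mathcal W(t,Y)$ and transport $f_0$ along the characteristics. For small $\tau$, each characteristic issued from the support of $f_0$ is reflected at most once, and the reflections at $Y$ are uniformly transversal. So the pressure balance is the equation $F=0$, and $f_t$ vanishes near $(Y(t),W(t))$.

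On each side of $Y(t)$, the function $f_t$ is Lipschitz outside the lines $x=vt$, $x=1+vt$ and $x=Y_0+vt$. It is continuous across these lines because $f_0$ satisfies the boundary conditions. Hence $f_t$ is Lipschitz on each side, uniformly in $t$, and (R1)--(R4) hold for some $A$.

$(ii)$ Under \eqref{close} with $\eps$ small, we have $F(t,x,0)=O(\eps)$, and $\partial_WF\le-c$ for $|W|\le v_0/2$. This holds for $t$ and $|x-Y_*|$ smaller than constants which depend only on $v_1$ and $Y_*$. Hence $|\mathcal W|\le C\eps$, and the construction works with a time step $\tau$ independent of $\eps$ and of the Lipschitz constant of $f_0$. A reflection changes the speed by at most $C\eps$. Since $\pi_\pm$ are even and Lipschitz, \eqref{close} holds at time $\tau$ with $C\eps$ in place of $\eps$. We repeat this $\lceil T/\tau\rceil$ times.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bourgain} J. Bourgain. Periodic nonlinear Schr\"odinger equation and invariant measures. \emph{Comm. Math. Phys.} 166 (1994).

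\bibitem{BT} N. Burq and L. Thomann. Almost sure scattering for the one dimensional nonlinear Schr\"odinger equation. Preprint, arXiv, December 2020.

\bibitem{CCL} E. Caglioti, N. Chernov and J. L. Lebowitz. Stability of solutions of hydrodynamic equations describing the scaling limit of a massive piston in an ideal gas. \emph{Nonlinearity} 17 (2004).

\bibitem{CL} N. Chernov and J. L. Lebowitz. Dynamics of a massive piston in an ideal gas: oscillatory motion and approach to equilibrium. \emph{J. Stat. Phys.} 109 (2002).

\bibitem{CLS1} N. Chernov, J. L. Lebowitz and Ya. G. Sinai. Dynamics of a massive piston in an ideal gas. \emph{Russian Math. Surveys} 57 (2002).

\bibitem{CLS2} N. Chernov, J. L. Lebowitz and Ya. G. Sinai. Scaling dynamics of a massive piston in a cube filled with ideal gas: exact results. \emph{J. Stat. Phys.} 109 (2002).

\bibitem{CFS} I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai. \emph{Ergodic theory}. Springer, 1982.

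\bibitem{DGL} D. D\"urr, S. Goldstein and J. L. Lebowitz. A mechanical model of Brownian motion. \emph{Comm. Math. Phys.} 78 (1981).

\bibitem{Holley} R. Holley. The motion of a heavy particle in an infinite one dimensional gas of hard spheres. \emph{Z. Wahrsch. Verw. Gebiete} 17 (1971).

\bibitem{LPS} J. L. Lebowitz, J. Piasecki and Ya. G. Sinai. Scaling dynamics of a massive piston in an ideal gas. In \emph{Hard ball systems and the Lorentz gas}, Encyclopaedia Math. Sci. 101, Springer, 2000.

\bibitem{Lieb} E. H. Lieb. Some problems in statistical mechanics that I would like to see solved. \emph{Physica A} 263 (1999).

\bibitem{NS} A. I. Neishtadt and Ya. G. Sinai. Adiabatic piston as a dynamical system. \emph{J. Stat. Phys.} 116 (2004).

\bibitem{OVY} S. Olla, S. R. S. Varadhan and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155 (1993).

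\bibitem{Wright} P. Wright. The periodic oscillation of an adiabatic piston in two or three dimensions. \emph{Comm. Math. Phys.} 275 (2007).

\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22 (1991).

\end{thebibliography}

\end{document}
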